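\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hh}{\mathsf h}
\newcommand{\kk}{\mathsf k}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lrb}[1]{\langle #1\rangle}

\begin{document}

\title{Symmetric exclusion as a random environment: the critical scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a one-dimensional random walk that jumps at rate $\lambda_n$ on top of a stationary exclusion process of rate $n^2$. Jara and Menezes proved a Gaussian invariance principle for $\lambda_n=n$. For simple symmetric exclusion, at or near a density where the mean drift vanishes, we find the scaling limit in the whole range $n\le\lambda_n=O(n^{3/2})$. It is Gaussian for $\lambda_n\ll n^{3/2}$. For $\lambda_n$ of order $n^{3/2}$ it is the path of a particle transported by the gradient of the stochastic heat equation. We construct this process and determine its short-time behavior, answering two questions of Huveneers and Simenhaus, and we show that it is not a fractional Brownian motion. For general speed-change exclusion at zero drift, we prove convergence to fractional Brownian motion whenever $n\ll\lambda_n\le n^{3/2-\eps}$.
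\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a random walk driven by an exclusion process on $\ZZ$ that evolves much faster than the walk. The model is defined in Section \ref{s:results}, but a special case conveys the idea. Particles perform symmetric exclusion at rate $n^2$, in equilibrium at density $1/2$. A walker jumps at rate $\lambda_n$, preferring the right when it stands on a particle and the left when it stands on a hole. For $\lambda_n=n$, Jara and Menezes \cite{JM} showed that the walk converges to the sum of a Brownian motion and a fractional Brownian motion of Hurst index $3/4$. In that regime the walker travels a distance $\sqrt n$, while the relevant density fluctuations have wavelength $n$.

We let $\lambda_n$ grow. The fractional Brownian motion persists as long as $\lambda_n\ll n^{3/2}$. At $\lambda_n=n^{3/2}$ the two lengths become comparable, and the limit solves
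\begin{equation}\label{formal}
\dot X_t=a\,\partial_u h(t,X_t),
\end{equation}
where $h$ solves the stochastic heat equation. In other words, \cite{JM} describes a walker of small rate $\lambda$ in an environment of rate one up to times of order $\lambda^{-2}$, and we describe it up to times of order $\lambda^{-4}$.

Two lines of research lead to this problem. The first is the study of random walks in slowly mixing dynamical environments, for which symmetric exclusion was proposed as a test case in \cite{AHR}. For the nearest-neighbor walk at fixed rates, Brownian limits are known when the speed is not zero \cite{HS15,HKT}, and this covers all densities but at most one \cite{CKR}. At the exceptional density even the order of the fluctuations is unknown. The slowed walk was introduced in \cite{AFJV}, where its law of large numbers is proved. Its large deviations are the subject of \cite{AJV}. To our knowledge, the invariance principle of \cite{JM} has not previously been extended to faster walkers.

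The second is the motion of a passive particle on a fluctuating interface. Equation \eqref{formal}, and a crossover from the exponent $3/4$ to a slower regime, were studied heuristically and numerically in \cite{BP,H}. The equation has no classical meaning, because $\partial_uh(t,\cdot)$ is a white noise. Huveneers and Simenhaus \cite{HS23} asked whether $X$ can be defined, how it behaves at short times, and how it behaves at long times. They solved a variant in which $h$ follows the deterministic heat equation, and observed that \cite{JM} reaches the putative process $X$ only on a shrinking time interval. We answer their first two questions, and we prove that $X$ is the limit of the walk on time intervals of any fixed length.

The entropy production bound behind \cite{JM} is of order $(\lambda_n/n)^2$, so a different method is needed. Our main tool is a change of variables. We measure the position of the walker with the density $e^{-ah}$, which cancels the singular drift in \eqref{formal}. What remains is a martingale and a quadratic term that is regular enough to be integrated along the path. In the new coordinate, the distance between two solutions behaves like a Feller diffusion started at zero, which gives uniqueness.

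Several ingredients are borrowed. The change of variables is in the spirit of Zvonkin \cite{Z}, and on the lattice it uses the exponential transform of G\"artner \cite{G} and Bertini and Giacomin \cite{BG}. The bound on the quadratic term is a weighted form of the second-order Boltzmann--Gibbs principle \cite{GJ14}, proved with forward and backward martingales \cite{LZ}. Integration along the path is nonlinear Young integration, as in \cite{CG}. The uniqueness lemma adapts the argument of Yamada and Watanabe \cite{YW}. For speed-change dynamics we use norms weighted by the degree, a device familiar from \cite{LOV,B}.

Three cases are left open. We do not treat $\lambda_n\gg n^{3/2}$, which is tied to the third question of \cite{HS23}; on that question we prove only that $X$ is not a fractional Brownian motion. For speed-change dynamics we reach every exponent below $3/2$, but not the critical scale itself. Finally, when $\lambda_n\gg n$ our theorems require the mean drift to vanish in the limit.

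\section{Notation and results}\label{s:results}

\subsection{A warm-up example}

Run the simple symmetric exclusion process (SSEP) at rate $n^2$ per bond, in equilibrium at density $1/2$. Fix $p\in(1/2,1)$. The walker $x^n_t$ jumps to a neighbor at rate $\lambda_n$. It chooses the right with probability $p$ if it stands on a particle, and with probability $1-p$ otherwise. Put $a=2(2p-1)$. Then, in law,
\[
\frac{\sqrt n}{\lambda_n}\,x^n_t\longrightarrow
\begin{cases}
B_t+a\int_0^t\partial_uh(s,0)\,ds&\text{if }\lambda_n=n,\\[2pt]
a\int_0^t\partial_uh(s,0)\,ds&\text{if }n\ll\lambda_n\ll n^{3/2},\\[2pt]
X_t&\text{if }\lambda_n=n^{3/2}.
\end{cases}
\]
Here $h$ is defined in \eqref{she} below, $B$ is an independent Brownian motion, and $X$ solves \eqref{formal}. The first line is the result of \cite{JM}.

\subsection{General setting}

Let $\Omega=\{0,1\}^{\ZZ}$ and $\theta_x\eta(y)=\eta(x+y)$. Let $\eta^{x,x+1}$ be the configuration $\eta$ with the values at $x$ and $x+1$ exchanged, and put $f^{x,x+1}(\eta)=f(\eta^{x,x+1})$. Fix a strictly positive local function $c$ that does not depend on $\eta(0)$ and $\eta(1)$. The \emph{lattice gas} has generator
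\[
L_bf=\sum_{x\in\ZZ}(c\circ\theta_x)\,(f^{x,x+1}-f)
\]
and semigroup $P_t$. The SSEP is the case $c\equiv1$. The Bernoulli product measures $\nu_\rho$ are reversible. We write $\lrb{\cdot,\cdot}$ for the inner product of $L^2(\nu_\rho)$, $\chi=\rho(1-\rho)$, and $D(\rho)$ for the bulk diffusion coefficient.

Let $r_z\ge0$ be local functions indexed by a finite subset of $\ZZ\setminus\{0\}$, and put
\[
\omega=\sum_z z\,r_z,\qquad v(\rho)=\nu_\rho(\omega),\qquad \sigma^2=\sum_z z^2\nu_\rho(r_z).
\]
For each $n$ choose a density $\rho_n$ and a rate $\lambda_n$, and set $\lambda=\lambda_n/n^2$. Let $\eta_t$ be the lattice gas started from $\nu_{\rho_n}$. Let $x_t$ be the walk that starts at $0$ and jumps from $x$ to $x+z$ at rate $\lambda r_z(\theta_x\eta_t)$. We study
\[
x^n_t=x_{tn^2},\qquad Z^n_t=\frac{\sqrt n}{\lambda_n}\big(x^n_t-\lambda_nv(\rho_n)t\big).
\]

Let $J_t(x)$ be the net current from $x$ to $x+1$ up to time $t$. The \emph{height function} is defined by
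\[
\hh_0(0)=0,\qquad \hh_t(x)-\hh_t(x-1)=\eta_t(x)-\rho_n,\qquad \hh_t(x)=\hh_0(x)-J_t(x),
\]
and we put $h^n(t,u)=n^{-1/2}\hh_{tn^2}(\lceil nu\rceil)$. Its continuous counterpart is the mild solution of
\begin{equation}\label{she}
dh=\Delta h\,dt+\sqrt{2\chi}\,d\mc W.
\end{equation}
Here $d\mc W$ is a space-time white noise, and $h(0,\cdot)$ is an independent two-sided Brownian motion of variance $\chi$. Let $\varphi$ be a smooth, compactly supported probability density. Put $\varphi_\eps=\eps^{-1}\varphi(\cdot/\eps)$, and let $h^\eps=h*\varphi_\eps$ be the convolution in space.

Our first result constructs the limit process.

\begin{theorem}\label{t:ode}
Let $a,b,v_2\in\RR$ and $\kappa\ge0$. As $\eps\to0$, the solution of
\begin{equation}\label{ode}
\dot Z^\eps_t=a\,\partial_uh^\eps(t,bt+\kappa Z^\eps_t)+\kappa v_2,\qquad Z^\eps_0=0,
\end{equation}
converges in probability, locally uniformly in time, to a process $Z$ that does not depend on the choice of $\varphi$. If $\kappa=0$, then $Z$ is a centered Gaussian process with stationary increments, and
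\[
\EE Z_t^2=2a^2\chi\int_0^t(t-s)\,\frac{e^{-b^2s/4}}{\sqrt{4\pi s}}\,ds.
\]
\end{theorem}

Equation \eqref{ode} has a global solution, since $\partial_uh^\eps$ is smooth in $u$ and grows at most linearly. For the SSEP, define
\begin{equation}\label{v2}
v_2(\rho)=\int_0^\infty\lrb{\psi,P_t\omega}\,dt,\qquad \psi=\sum_z(r_z\circ\theta_{-z}-r_z).
\end{equation}
We will see that this integral converges and is continuous in $\rho$. It vanishes in the warm-up example, and it equals $-\chi/2$ if $r_1=\eta(0)$ and $r_{-1}$ is constant. Our main result is the following.

\begin{theorem}\label{t:main}
Let $c\equiv1$, $\lambda_n\ge n$ and $\rho_n\to\rho\in(0,1)$. Assume that
\[
\kappa_n:=\frac{\lambda_n}{n^{3/2}}\to\kappa,\qquad \frac n{\lambda_n}\to\mu,\qquad b_n:=\frac{\lambda_nv(\rho_n)}n\to b,
\]
with finite limits. Then $(h^n,Z^n)$ converges in law, locally uniformly, to
\[
\big(h,\;Z+\sqrt\mu\,\sigma B\big).
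\]
Here $Z$ is given by Theorem \ref{t:ode} with $a=v'(\rho)$ and $v_2=v_2(\rho)$, and $B$ is a standard Brownian motion independent of $h$.
\end{theorem}

The choice $\lambda_n=n$, $\rho_n=\rho$ gives the theorem of \cite{JM} for the SSEP. The choice $\kappa>0$ covers densities within $O(n^{-1/2})$ of a zero of $v$. Below the critical scale we can also treat the general lattice gas of \cite{JM}.

\begin{theorem}\label{t:gas}
Let $c$ be arbitrary, $\rho_n=\rho\in(0,1)$ and $v(\rho)=0$. Assume that $\lambda_n/n\to\infty$ and that $\lambda_n\le n^{3/2-\eps}$ for some $\eps>0$. Then $Z^n$ converges in law, locally uniformly, to a fractional Brownian motion of variance
\begin{equation}\label{fbm}
\frac{4\,v'(\rho)^2\chi}{3\sqrt{\pi D(\rho)}}\;t^{3/2}.
\end{equation}
\end{theorem}

Part i) of the last theorem proves the short-time conjecture stated in \cite{HS23}. Part ii) shows that the fractional Brownian regime ends exactly at the scale $n^{3/2}$.

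\begin{theorem}\label{t:times}
In Theorem \ref{t:ode}, assume that $\gamma:=\kappa a\ne0$, and put $X_t=bt+\kappa Z_t$.
\begin{itemize}
\item[i)] For each $s\ge0$, the process $\tau^{-3/4}(X_{s+\tau t}-X_s)$, $t\in[0,1]$, converges in law as $\tau\to0$ to a fractional Brownian motion of variance $\frac{4\gamma^2\chi}{3\sqrt\pi}t^{3/2}$.
\item[ii)] The law of $(X_t)_{t\ge0}$ is not that of a fractional Brownian motion of Hurst index $3/4$ plus a linear function.
\end{itemize}
\end{theorem}

\subsection{The environment process}

Fix a positive integer $T$. Until Section \ref{s:tight} we use the unscaled time, which ranges over $[0,Tn^2]$, and we write $\rho,\nu,v$ for $\rho_n,\nu_{\rho_n},v(\rho_n)$. Under our hypotheses,
\[
\lambda\le Cn^{-1/2},\qquad \lambda|v|\le Cn^{-1}.
\]
The \emph{environment process} $\xi_t=\theta_{x_t}\eta_t$ has generator $L_b+\lambda L^{rw}$, where
\[
L^{rw}f=\sum_zr_z\,(f\circ\theta_z-f).
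\]

Constants do not depend on $n$ or on the time and space variables. We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$. For a deterministic $A$, the notation $F\prec A$ means that $\|F\|_p\le C_{p,\eps}n^\eps A$ for all $p<\infty$ and $\eps>0$. This relation is preserved by products, sums and integrals. The next lemma transfers equilibrium estimates to the position of the walker.

\begin{lemma}\label{l:transfer}
For $V\in L^2(\nu)$ we have $\EE|V(\xi_t)|\le Cn^2\|V\|_{L^2(\nu)}$. If random variables $F(x,y)$ satisfy $\|F(x,y)\|_p\le C_pA$ for all $x,y,p$, then $F(x_s,x_t)\prec A$.
\end{lemma}

\begin{proof}
The number of jumps during $[s,t]$ is dominated by a Poisson variable of mean $C\lambda(t-s)$. Hence $\sum_x\PP(x_t=x)^{1/2}\le Cn^2$ and $\sum_{x,y}\PP(x_s=x,x_t=y)^{1/2}\le Cn^4$. Decompose according to the position and use the Cauchy--Schwarz inequality. This gives the first bound, and also $\|F(x_s,x_t)\|_p\le C_pn^{4/p}A$. Since $p$ is arbitrarily large, the second bound follows.
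\end{proof}

For the SSEP, $m_t(x)=J_t(x)-\int_0^t(\eta_r(x)-\eta_r(x+1))\,dr$ is a martingale. The time reversal of $\eta$ on $[s,t]$ is again a stationary SSEP, with the opposite current. Let $\hat m(x)$ be its martingales. Adding the two decompositions of $\int G\,dJ(x)$, we get
\begin{equation}\label{fb}
2\int_s^tG_r\,(\eta_r(x)-\eta_r(x+1))\,dr=-\int G\,dm(x)-\int\hat G\,d\hat m(x)
\end{equation}
for any step process $G$ that has no jump in common with $J(x)$. Here $\hat G$ is the reversal of $G$.

\begin{lemma}\label{l:height}
For the SSEP and every $\alpha>0$,
\[
\EE\exp\Big(\frac{\alpha\,|\hh_t(y)-\hh_s(x)|}{(1+|t-s|^{1/2}+|x-y|)^{1/2}}\Big)\le C(\alpha).
\]
\end{lemma}

\begin{proof}
For $s=t$ this is Hoeffding's inequality. For $x=y$ and $s<t$, put $\ell=\lceil(t-s)^{1/2}\rceil$. By the first case, we may replace $\hh(x)$ by its average over $\ell$ consecutive sites. The increment of $J$ is half the difference of the increments of $m$ and $\hat m$. So the increment of the average is half the difference of two martingales with jumps of size $1/\ell$ and total jump rate at most $\ell$. After division by $\sqrt\ell$, these have bounded exponential moments.
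\end{proof}

The analogous Gaussian bound holds for $h$ and, uniformly in $\eps$, for $h^\eps$, without the term $1$ in the denominator.

\subsection{Auxiliary results}

We use the following known facts.

\subsubsection{Martingales}
For a local martingale $M$ starting at zero and $p\ge2$, Burkholder's inequality \cite{Bu} reads
\begin{equation}\label{bdg}
\big\|\sup|M|\big\|_p\le C_p\big(\|\lrb M^{1/2}\|_p+\|\sup_r|M_r-M_{r-}|\|_p\big).
\end{equation}
Suppose that $M$ is a sum of integrals of predictable processes $G_i$ against compensated counting processes, with bounded rates and no common jumps. Then \eqref{bdg} gives
\begin{equation}\label{bdg2}
\|M_t-M_s\|_p\le C_p(1+t-s)^{1/2}\sup_{s\le r\le t}\Big\|\Big(\sum_iG_i(r)^2\Big)^{1/2}\Big\|_p.
\end{equation}
We also use the martingale central limit theorem \cite[Section VIII.3]{JS}. Vector martingales with vanishing jumps and with brackets converging to deterministic continuous functions converge to a Gaussian martingale, independent of the initial data.

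\subsubsection{Polynomials}
If $V$ has degree at most $k$ in the occupation variables, then $\|V\|_{L^p(\nu)}\le C(k,p)\|V\|_{L^2(\nu)}$, uniformly for $\rho$ in compact subsets of $(0,1)$ \cite[Chapter 10]{OD}. For the SSEP with a deterministic initial configuration, \cite[Proposition VIII.1.7]{L} gives
\begin{equation}\label{liggett}
\PP(\eta_t\equiv1\text{ on }A)\le\prod_{x\in A}\PP(\eta_t(x)=1).
\end{equation}

\subsubsection{Additive functionals at a fixed site}
If $v(\rho)=0$, then $n^{-3/2}\int_0^{tn^2}\omega(\eta_s)\,ds$ converges in law to the fractional Brownian motion of variance \eqref{fbm}. This is \cite[Theorem 2.5]{GJ13}; see \cite[Theorem 1.3]{GYZ} for the constant.

\section{Semigroup bounds and replacement lemma}

We first prove decay estimates for the lattice gas. They lead directly to Theorem \ref{t:gas}. We then use them to control the local error that arises in the proof of Theorem \ref{t:main}.

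\subsection{Semigroup bounds}

Put $\bar\xi(x)=\xi(x)-\rho$. The functions $\Psi_A=\prod_{x\in A}\chi^{-1/2}\bar\xi(x)$, with $A$ finite, form an orthonormal basis of $L^2(\nu)$. Exchanges and shifts act on this basis by moving the set $A$. Define $\mc N\Psi_A=|A|\Psi_A$ and
\begin{gather*}
|V|_q=\|(1+\mc N)^qV\|_{L^2(\nu)},\qquad |V|=|V|_0,\\
\nabla V=V\circ\theta_1-V,\qquad \mc D(V)=\tfrac12\sum_x|V^{x,x+1}-V|^2 .
\end{gather*}
Fix a finite interval $\Lambda$ containing the supports of the $r_z$. Let $\Pi$ be the projection onto the span of the $\Psi_A$ with $A\cap\Lambda\neq\emptyset$. If $f$ has mean zero and support in $\Lambda$, then
\begin{equation}\label{mult}
|fV|_q\le C|V|_q,\qquad (1-\Pi)\big(f\,(1-\Pi)V\big)=0 .
\end{equation}
With $\bar r_z=r_z-\nu(r_z)$, there are finite linear combinations of shifts $\mathsf T_z$ and $\mathsf T$ such that
\begin{equation}\label{rw}
L^{rw}V=\sum_z\bar r_z\,\mathsf T_z\nabla V+v\,\nabla V+\mathsf T\nabla^2V .
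\end{equation}
Shifts commute with $P_t$ and preserve all the norms $|\cdot|_q$.

\begin{lemma}\label{l:semigroup}
If $V$ is homogeneous of degree $k$, then
\begin{equation}\label{static}
|\nabla V|^2\le k^2\mc D(V)\le4k^3|V|^2,\qquad |\Pi V|^2\le2k|\Lambda|\,|V|\,|\nabla V|.
\end{equation}
For every $q\in\RR$ and every $V$, with constants depending on $q$, we have $|P_tV|_q\le C|V|_q$ and
\begin{equation}\label{decay}
|\nabla P_tV|_q\le\frac{C|V|_{q+1}}{(1+t)^{1/2}},\qquad
|\Pi P_tV|_q+|P_t\Pi V|_q\le\frac{C|V|_{q+1}}{(1+t)^{1/4}}.
\end{equation}
\end{lemma}

\begin{proof}
The form $\mc D(V)$ is the sum of the squared differences of the coefficients of $V$ over the pairs of sets that differ by one exclusion move. Each set admits at most $2k$ moves. We pass from $A$ to $A+1$ by $k$ moves, starting with the rightmost point, and for each $j$ the $j$-th move determines $A$. This proves the first part of \eqref{static}.

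Next put $\phi(x)=|\Pi(V\circ\theta_x)|$. Then
\[
\sum_x\phi(x)^2\le k|\Lambda||V|^2,\qquad \sum_x(\phi(x+1)-\phi(x))^2\le k|\Lambda||\nabla V|^2.
\]
The second part of \eqref{static} follows from $\phi(0)^2\le\sum_x|\phi(x+1)^2-\phi(x)^2|$.

Let $\mathsf m=((K+\mc N)\wedge R)^q$. This operator preserves local functions and commutes with exchanges. Hence $S_t=\mathsf mP_t\mathsf m^{-1}$ is the semigroup of the form
\[
\mc E(U,V)=\tfrac12\sum_x\big\langle\mathsf m(c\circ\theta_x)\mathsf m^{-1}(U^{x,x+1}-U),\;V^{x,x+1}-V\big\rangle .
\]
Multiplication by $c\circ\theta_x$ changes the degree by a bounded amount. Therefore, for $K$ large and every $R$, the operator $\mathsf m(c\circ\theta_x)\mathsf m^{-1}-c\circ\theta_x$ has norm at most $\frac12\min c$. It follows that
\[
\operatorname{Re}\mc E(U,U)\ge C^{-1}\mc D(U),\qquad |\mc E(U,U)|\le C\mc D(U).
\]
So $S_t$ is an analytic contraction semigroup with $\|t\partial_tS_t\|\le C$, uniformly in $R$ \cite[Section IX.1]{K}. In particular $\mc D(S_tU)\le Ct^{-1}|U|^2$. Letting $R\to\infty$, we get
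\[
|P_tV|_q\le C|V|_q,\qquad \mc D\big((1+\mc N)^qP_tV\big)\le Ct^{-1}|V|_q^2.
\]
By \eqref{static}, these imply the bounds on $\nabla P_t$ and $\Pi P_t$. The bound on $P_t\Pi$ is dual to the bound on $\Pi P_t$ with index $-q-1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:gas}}

Put $A_t=\int_0^t\omega(\xi_r)\,dr$. The difference $Z^n_t-n^{-3/2}A_{tn^2}$ is a martingale of variance at most $Ctn/\lambda_n$, which tends to zero. We compare the moments of $A$ with those of $\int_0^t\omega(\eta_r)\,dr$.

For $\tau\ge1$ put
\[
[V]_{\tau,q}=|(1-\Pi)V|_q+\tau^{-1/4}|\Pi V|_q.
\]
Let $s\le\tau$, and let $f$ be as in \eqref{mult}. By \eqref{mult} and \eqref{decay},
\[
|P_sV|_q\le C\tau^{1/4}(1+s)^{-1/4}[V]_{\tau,q+1},\qquad
[fP_sV]_{\tau,q}\le C(1+s)^{-1/4}|V|_{q+1}.
\]
Split $P_s$ into two or three equal factors, and use \eqref{decay} and \eqref{rw} with $v=0$. This gives
\begin{equation}\label{letters}
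\begin{aligned}
[\omega P_sV]_{\tau,q}&\le C\tau^{1/4}(1+s)^{-1/2}[V]_{\tau,q+3},\\
[\lambda L^{rw}P_sV]_{\tau,q}&\le C\lambda\tau^{1/4}(1+s)^{-1}[V]_{\tau,q+3}.
\end{aligned}
\end{equation}
For $\tau\le Tn^2$, the integrals of the two prefactors over $s\in[0,\tau]$ are at most $C\tau^{3/4}$ and $C\delta_n$, where $\delta_n=n^{-\eps}\log n$. Note also that $[\omega]_{\tau,q}\le C\tau^{-1/4}$ and $|\nu(V)|\le[V]_{\tau,0}$.

Let $Q_t$ be the semigroup of $\xi$. A mixed moment of $A$ of order $k$ is an integral, over ordered times, of
\[
\nu\big(Q_{t_1}\,\omega\,Q_{t_2-t_1}\,\omega\cdots Q_{t_k-t_{k-1}}\,\omega\big).
\]
Apply the formula $Q_t=P_t+\int_0^tQ_{t-s}\,\lambda L^{rw}P_s\,ds$ repeatedly to the rightmost remaining $Q$. Stop when no $Q$ is left, or when $J$ factors $L^{rw}$ have appeared. There are boundedly many terms, of two kinds.

A term of the first kind is an integral of $\nu(K_1P_{s_1}\cdots K_iP_{s_i}\omega)$. Here $k-1$ of the operators $K_l$ are multiplications by $\omega$, and the other $j<J$ equal $\lambda L^{rw}$. The variables of integration are the gaps $s_l$ and one further time. By \eqref{letters} with $\tau=Tn^2$, this term is at most $C\tau^{3k/4}\delta_n^j$. The terms with $j=0$ add up to the corresponding moment of $\int_0^t\omega(\eta_r)\,dr$.

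A term of the second kind is an integral of $\EE[F\,V(\xi_t)]$, where $F$ is bounded and $V$ is a word as above with $J$ factors $\lambda L^{rw}$. By Lemma \ref{l:transfer} and \eqref{letters}, it is at most $C_Jn^{C(k)}\delta_n^J$. This tends to zero if $J$ is large.

Thus the two functionals, divided by $n^{3/2}$, have asymptotically equal mixed moments, and these moments are bounded. The functional at a fixed site converges to fractional Brownian motion, so its moments converge to the Gaussian ones. This proves the convergence of the finite-dimensional distributions of $Z^n$.

For tightness, expand $\EE(A_{s+\tau}-A_s)^2$ in the same way, with $\tau\ge1$. Take as variables the gaps and the time of the first factor $\omega$, which ranges over an interval of length $\tau$. Use $[\cdot]_{\tau,q}$ for the gaps after that time, and the smaller norm $[\cdot]_{Tn^2,q}$ for the gaps before it. We obtain $\EE(A_{s+\tau}-A_s)^2\le C\tau^{3/2}$. This bound is trivial for $\tau\le1$, and Kolmogorov's criterion applies. \qed

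\subsection{Replacement lemma}

From now on $c\equiv1$. We use the convention $\sum_{0<y\le z}=-\sum_{z<y\le0}$ for $z<0$. Put
\[
a=v'(\rho),\qquad\beta=\lambda a,\qquad W_t=e^{-\beta\hh_t(x_t)},\qquad H_y=\sum_{0<j\le y}\bar\xi(j),
\]
and define the local functions
\[
g=\omega-v-a\bar\xi(1),\qquad \kk=\frac{a^2}2\bar\xi(1)^2-a\sum_zr_z\sum_{0<y\le z}H_y .
\]

\begin{proposition}[Replacement lemma]\label{p:repl}
Uniformly over $0\le t-s\le\tau_*:=n^{1.01}$,
\[
W_s^{-1}\int_s^tW_r\,\big(g+\lambda(\kk-v_2(\rho))\big)(\xi_r)\,dr\prec n^{0.505}.
\]
\end{proposition}

\begin{proof}
By a \emph{polynomial} we mean a function of bounded degree with summable coefficients. On such functions the norms $|\cdot|_q$ are equivalent. Moreover $V(\xi_r)\prec|V|$, by Lemma \ref{l:transfer} and the equivalence of moments.

The semigroup $P_t$ acts on coefficients as the exclusion process on finite sets. It therefore preserves the degree and contracts the $\ell^1$ norm of the coefficients. By \eqref{liggett},
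\begin{equation}\label{nash}
|P_t\Psi_A|\le C(|A|)\,(1+t)^{-|A|/4}.
\end{equation}
Together with \eqref{decay}, this gives $|P_t\nabla f|\le C(1+t)^{-3/4}$ for local $f$. The function $g$ has mean zero. Its linear part is a gradient, because its coefficients sum to zero. Hence $|P_tg|\le C(1+t)^{-1/2}$, and
\begin{equation}\label{corrector}
U=\int_{t_1}^{t_2}P_rg\,dr\quad\text{satisfies}\quad|U|\le C(t_2-t_1)^{1/2},\quad\mc D(U)\le C\log(2+t_2).
\end{equation}
For the last bound, note that $\mc D(U)=\lrb{U,P_{t_1}g-P_{t_2}g}\le\int_{t_1}^{t_2}\lrb{g,P_{r+t_1}g}\,dr$.

\medskip
\noindent\textbf{Step 1: The weight.}
Let $\tau=t-s\le\tau_*$. We have $x_t-x_s\prec1+\lambda\tau$. By Lemmas \ref{l:transfer} and \ref{l:height},
\[
\hh_t(x_t)-\hh_s(x_s)\prec(1+\tau^{1/2}+\lambda\tau)^{1/2}\le Cn^{1/400}(1+\tau)^{1/4}.
\]
The same lemmas give $(W_t/W_s)^{\pm1}\prec1$ on the event $\{|x_t-x_s|\le n\}$. The complement contributes a negligible amount, by the Poisson tail of the number of jumps and the bound $|\hh_t(x_t)-\hh_t(x_s)|\le|x_t-x_s|$. Consequently,
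\begin{equation}\label{weight}
(W_t/W_s)^{\pm1}\prec1,\qquad W_t/W_s-1\prec\lambda n^{1/400}(1+\tau)^{1/4}.
\end{equation}

\medskip
\noindent\textbf{Step 2: Two general bounds.}
For a polynomial $U$, the drift of $W_tU(\xi_t)$ is $W_t\tilde LU(\xi_t)$, where
\[
\tilde LU=L_bU+(e^{\beta(\xi(0)-\xi(1))}-1)U^{0,1}+\lambda\sum_zr_z\,(e^{-\beta H_z}U\circ\theta_z-U).
\]
Put $\mc AU=a(\xi(0)-\xi(1))U^{0,1}+L^{rw}U$. Then
\[
(\tilde LU-L_bU-\lambda\mc AU)(\xi_r)\prec\lambda^2|U|.
\]
Dynkin's formula, \eqref{bdg2} and \eqref{static} give
\begin{equation}\label{dynkin}
W_s^{-1}\int_s^tW_r\tilde LU(\xi_r)\,dr\prec|U|+(1+t-s)^{1/2}\big(\mc D(U)^{1/2}+|\beta||U|\big).
\end{equation}
Apply this to $U=\int_0^{n^{1/4}}P_rV\,dr$, for which $V=P_{n^{1/4}}V-L_bU$. We find that every polynomial $V$ satisfies
\begin{equation}\label{average}
W_s^{-1}\int_s^tW_rV(\xi_r)\,dr\prec\tau_*\big(|P_{n^{1/4}}V|+n^{-1/4}|V|\big).
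\end{equation}
Both bounds also hold with $\beta$ replaced by $0$, that is, with $W=1$ and $\tilde L=L_b+\lambda L^{rw}$.

\medskip
\noindent\textbf{Step 3: The short-range part.}
Put $s_0=n^{1/20}$, $U_0=\int_0^{s_0}P_rg\,dr$, $g_1=P_{s_0}g$ and $V_0=\mc AU_0+\kk$. Up to an error $\prec\lambda^2s_0$,
\[
g+\lambda\kk=g_1-\tilde LU_0+\lambda V_0 .
\]
By \eqref{corrector} and \eqref{dynkin}, the term $\tilde LU_0$ contributes $\prec\tau_*^{1/2}=n^{0.505}$. The coefficients of $V_0$ have $\ell^1$ norm at most $Cs_0$. So, by \eqref{nash} and \eqref{average}, the term $\lambda(V_0-\nu(V_0))$ contributes $\prec\lambda\tau_*s_0n^{-1/16}=\lambda\tau_*n^{-1/80}$. This is smaller than $Cn^{0.505}$.

\medskip
\noindent\textbf{Step 4: The constant.}
We claim that $\nu(V_0)=v_2(\rho)+O(n^{-1/80})$. Put $I(f,f')=\int_0^\infty\lrb{f,P_rf'}\,dr$ and $e=\xi(1)-\xi(0)$. We have $\nu(\mc AU)=\lrb{\psi+ae,U}$, and $\psi+ae$ is a gradient. Therefore
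\[
\nu(\mc AU_0)=I(\psi+ae,g)+O(s_0^{-1/4}).
\]

The kernel $p_r$ of a single particle satisfies $p_r(0)-p_r(y)=O(r^{-3/2})$ and $\int_0^\infty(p_r(0)-p_r(y))\,dr=|y|/2$. With \eqref{nash}, this shows that \eqref{v2} converges, uniformly for $\rho$ in compact sets. It also shows that, for local $f$,
\[
I\big(\xi(y+1)-\xi(y),f\big)=\lrb{f,\Theta-H_y},\qquad\Theta=\tfrac12\sum_{j>0}\bar\xi(j)-\tfrac12\sum_{j\le0}\bar\xi(j),
\]
where only finitely many terms of $\Theta$ contribute. Hence $I(e,\omega)=\lrb{\omega,\Theta}$, $I(e,\bar\xi(1))=\chi/2$, and
\[
I(\psi,\bar\xi(1))=\sum_zI\big(r_z,\xi(1+z)-\xi(1)\big)=\lrb{\omega,\Theta}-\sum_z\sum_{0<y\le z}\lrb{r_z,H_y}.
\]
Adding these terms gives $I(\psi+ae,g)=v_2(\rho)-\nu(\kk)$, which proves the claim.

\medskip
\noindent\textbf{Step 5: The long-range part, without the weight.}
Let $G_{s,t}=\int_s^tg_1(\xi_r)\,dr$ with $t-s\le\tau$ and $1\le\tau\le\tau_*$. Take $U=\int_{s_0}^{s_0+\tau}P_rg\,dr$. By \eqref{corrector} and \eqref{dynkin} with $\beta=0$,
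\begin{equation}\label{far}
G_{s,t}-\lambda\int_s^tL^{rw}U(\xi_r)\,dr\prec\tau^{1/2}.
\end{equation}
Since $|\nabla U|\prec1$, we get $G_{s,t}\prec\tau^{1/2}+\lambda\tau\le C\tau^{1/2}n^{1/200}$. We also have the direct bound $G_{s,t}\prec\tau s_0^{-1/2}$. The geometric mean of the two is
\begin{equation}\label{far2}
G_{s,t}\prec\tau^{3/4}n^{1/400}s_0^{-1/4}.
\end{equation}

Now take $\tau=\tau_*$, and expand $L^{rw}U$ by \eqref{rw}. Write $U=P_{s_0/2}U'$, where $|\nabla U'|\prec1$ by \eqref{corrector}. By \eqref{decay},
\[
|\nabla^2U|+|\Pi\mathsf T_z\nabla U|\prec s_0^{-1/4}.
\]
Moreover $\lambda|v||\nabla U|\prec n^{-1}$. What remains is $V=\sum_z\bar r_z(1-\Pi)\mathsf T_z\nabla U$. By \eqref{mult} we have $\Pi V=V$, so $|P_{n^{1/4}}V|\prec n^{-1/16}$, and \eqref{average} applies with $\beta=0$. Returning to \eqref{far}, we obtain
\[
G_{s,t}\prec\tau_*^{1/2}+\tau_*(\lambda n^{-1/80}+n^{-1})\le Cn^{0.505}.
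\]

\medskip
\noindent\textbf{Step 6: Restoring the weight.}
Bisect $[s,t]$ repeatedly until the pieces have length at most one. Write $W_r-W_s$ as the telescoping sum of the increments of $W$ between the left endpoints of the successive pieces containing $r$. By \eqref{weight} and \eqref{far2}, a piece of length $\tau$ contributes
\[
\prec\lambda n^{1/200}s_0^{-1/4}\tau=\lambda n^{-3/400}\tau
\]
to $\int_s^t(W_r/W_s-1)g_1(\xi_r)\,dr$. The remainder on the finest pieces obeys the same bound, since $g_1(\xi_r)\prec s_0^{-1/2}$. There are $O(\log n)$ generations, so the total is $\prec\lambda\tau_*n^{-3/400}\le Cn^{0.505}$.
\end{proof}

\section{Tightness}\label{s:tight}

We now pass to macroscopic variables, and treat two approximations at once.
\begin{itemize}
\item[(L)] \emph{The lattice.} Here $h$ stands for $h^n$, $X_t=x^n_t/n$, and $\kappa,a,b,v_2$ stand for $\kappa_n,v'(\rho_n),b_n,v_2(\rho_n)$. Space variables lie in $n^{-1}\ZZ$, and $\int_x^yf\,du$ means $n^{-1}\sum_{x<u\le y}f(u)$. The symbols $\partial$ and $\Delta$ denote the forward difference quotient and the discrete Laplacian.
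\item[(M)] \emph{The mollified equation}, with $\kappa>0$. Here $h$ stands for $h^\eps$, and $X_t=bt+\kappa Z^\eps_t$.
\end{itemize}
Constants are uniform in $n$ and $\eps$, and $\limsup$ refers to $n\to\infty$ or $\eps\to0$. In both cases put
\[
\gamma=\kappa a,\qquad w=e^{-\gamma h},\qquad b'=b+\kappa^2v_2 .
\]

\subsection{A change of variables}

In case (L), an exchange replaces $w(u)$ by $w(u-\frac1n)w(u+\frac1n)/w(u)$. In case (M) we apply It\^o's formula. In both cases,
\begin{equation}\label{dw}
dw=(\Delta w+\kappa^2\bb)\,dt+\kappa\,d\mm,
\end{equation}
where $\mm(\cdot,u)$ is a martingale and
\[
\kappa^2\bb=
\begin{cases}
-\partial w(u-\frac1n)\,\partial w(u)/w(u)&\text{in case (L)},\\[2pt]
-(\partial w)^2/w+\gamma^2\chi R_\eps(0)\,w&\text{in case (M)}.
\end{cases}
\]
Here $R_\eps=\varphi_\eps*\varphi_\eps(-\,\cdot)$. In case (M), $d\mm=-a\sqrt{2\chi}\,w\,d(\mc W*\varphi_\eps)$. In both cases, for predictable $f$, the bracket of $\iint f\,d\mm\,du$ is at most $C\iint f^2w^2\,du\,dt$. In case (L) its jumps are at most $Cn^{-3/2}|f|w$.

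\begin{lemma}\label{l:identity}
If $s\le t$ and $y$ is measurable with respect to the past at time $s$, then
\begin{equation}\label{key}
\begin{aligned}
&\int_y^{X_t}w(t,u)\,du-\int_y^{X_s}w(s,u)\,du+\int_s^t\partial w(r,y)\,dr\\
&\quad=b'\int_s^tw(r,X_r)\,dr+\kappa^2\int_s^t\!\!\int_y^{X_r}\bb\,du\,dr\\
&\qquad+\kappa\int_s^t\!\!\int_y^{X_{r-}}d\mm\,du+\kappa(N_t-N_s)+\kappa(E_t-E_s).
\end{aligned}
\end{equation}
In case (M), $N=E=0$. In case (L), $\kappa N$ is the compensated sum of the terms $\int_{X_{r-}}^{X_r}w(r,u)\,du$ over the jumps of the walk, and
\[
E_t=n^{-3/2}\int_0^{tn^2}W_r\big\{(g+\lambda(\kk-v_2))(\xi_r)+O(\lambda^2)\big\}\,dr .
\]
\end{lemma}

\begin{proof}
Integrating $\Delta w$ from $y$ to $X_r$ gives $\partial w(r,X_r)-\partial w(r,y)$. In case (M), the motion of the endpoint contributes $w\dot X=w(\gamma\,\partial h+b')=-\partial w+b'w$, which proves \eqref{key}.

In case (L), consider $\partial w(r,X_r)$ together with the compensator of the jumps of the walk. Their sum is $nW$ times
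\[
e^{-\beta\bar\xi(1)}-1+\lambda\sum_zr_z\sum_{0<j\le z}e^{-\beta H_j}=\lambda v+\lambda g+\lambda^2\kk+O(\lambda^3).
\]
It remains to note that $n\lambda v=b$ and $n\lambda^2=\kappa^2$.
\end{proof}

In case (L), the jumps of $\kappa N$ are at most $Cw/n$, and
\begin{equation}\label{bracket}
\frac{d\lrb N_t}{dt}=\frac n{\lambda_n}\sum_zr_z(\xi_{tn^2})\Big(n\int_{X_t}^{X_t+z/n}w(t,u)\,du\Big)^2.
\end{equation}

\subsection{The quadratic term}

For a rectangle $Q$ put $\mc B(Q)=\iint_Q\bb$. The next estimate does not involve the walker.

\begin{lemma}\label{l:quad}
Let $Q=[s,t]\times[x,y]$, with $\tau=t-s\le1$ and $l=y-x\le1$. For every $p$,
\[
\|\mc B(Q)/w(s,x)\|_p\le C_p\big(\tau^{3/4}l^{1/2}+\tau^{1/2}l\big).
\]
\end{lemma}

\begin{proof}
In case (L) we have $|\bb|\le Cnw$, so we may assume that $\tau\ge n^{-2}$. Let $\ell=\sqrt\tau$, rounded up to the lattice in case (L). Let $\mathsf e$ equal $1$ on $(-\infty,y]$, equal $0$ on $[y+\ell,\infty)$, and be linear in between. Put
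\[
F=\partial w/w,\qquad G(u)=\mathsf e(u)\big(w(u\wedge y)-w(x)\big)\mathbf 1_{u\ge x}.
\]
By parts, the integral over $[x,y]$ of the product term in $\kappa^2\bb$ equals
\begin{equation}\label{parts}
\int G\,\partial F\,du-\big(w(y)-w(x)\big)\frac1\ell\int_y^{y+\ell}F\,du .
\end{equation}
By Lemma \ref{l:height}, after division by $w(s,x)$ or by $w(t,x)$, both $G$ and $w(y)-w(x)$ have $L^p$ norm at most $C\kappa l^{1/2}$. The average of $F$ has $L^p$ norm at most $C\kappa\ell^{-1/2}$. So the time integral of the second term in \eqref{parts} is bounded by $C\kappa^2\tau^{3/4}l^{1/2}$.

Consider the first term in case (L). We have
\[
\partial F(u)=n^2\beta_1\big(\eta(nu+2)-\eta(nu+1)\big),\qquad|\beta_1|\le C\kappa n^{-1/2}.
\]
The process $G(u)$ does not jump when this bond is crossed, so \eqref{fb} applies. The process $G/w(s,x)$ is adapted to the forward filtration, and $G/w(t,x)$ is adapted to the backward one. The ratio $w(t,x)/w(s,x)$ has bounded moments. Hence \eqref{bdg2} bounds both martingales by
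\begin{equation}\label{twomart}
C\kappa^2l^{1/2}\big(\tau(l+\ell)\big)^{1/2},
\end{equation}
which proves the lemma in this case.

In case (M), $\partial F=-\gamma\Delta h$. The increments of $h$ are reversible in law. Add the forward and backward It\^o integrals of $G(u)$ against $h(u)$. This shows that $-\iint G\Delta h$ is half the sum of two martingales and of $\int[G(u),h(u)]\,du$, where $[\cdot,\cdot]$ is the covariation on $[s,t]$. The martingales again contribute at most \eqref{twomart}. The covariation contributes
\[
-\gamma^2\chi\int_s^t\Big\{R_\eps(0)\int_x^yw\,du+\int_0^\infty\big(w(y)\mathsf e(y+z)-w(x)\mathsf e(x+z)\big)R_\eps(z)\,dz\Big\}\,dr .
\]
The first term in braces cancels the term $\gamma^2\chi R_\eps(0)w$ in $\kappa^2\bb$. The second is at most $|w(y)-w(x)|+w(x)\min(1,l/\ell)$ in absolute value. It therefore contributes at most $C\kappa^2\tau^{3/4}l^{1/2}$.
\end{proof}

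\subsection{Induction over scales}

The letters $\tau,\tau',\delta$ now denote negative powers of $2$. Put $\ell_\tau=\tau^{3/5}$, rounded up to the lattice in case (L). Let $\tau_0$ be the largest power of $2$ not exceeding $n^{-3/2}$ in case (L), and let $\tau_0=0$ in case (M). A \emph{$\tau$-window} is an interval $[k\tau,(k+1)\tau]\subset[0,T]$.

For a $\tau$-window starting at $s$, a time $t$ in it, and $\ell=\ell_\tau$, define
\begin{align*}
\mc I_{s,t}[f,X]={}&\frac1\ell\int_{X_s}^{X_s+\ell}\Big(\int_y^{X_t}f(t,u)\,du-\int_y^{X_s}f(s,u)\,du\Big)dy\\
&+\frac1\ell\int_s^t\big(f(r,X_s+\ell)-f(r,X_s)\big)\,dr .
\end{align*}
In case (L), the average in $y$ is over the lattice points of $[X_s,X_s+\ell)$. Thus $\mc I_{s,t}[w,X]$ is the average over $y$ of the left side of \eqref{key}. Put
\[
\mc J^\tau_t[f,X]=\sum_k\mc I_{k\tau\wedge t,\,(k+1)\tau\wedge t}[f,X].
\]
This functional is linear in $f$, and $\mc J^\tau_t[1,X]=X_t$. For fixed $\tau$, it passes to the limit when $f$ and $X$ converge locally uniformly to continuous functions.

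\begin{proposition}\label{p:tight}
There are events $\mc G_\delta$, with $\lim_{\delta\to0}\limsup\PP(\mc G_\delta^c)=0$, on which the oscillation of $X$ on every $\tau$-window is at most $\tau^{3/5}$, for $\tau_0\le\tau\le\delta$. The pair $(h,X)$ is tight, with continuous limits. Moreover,
\begin{equation}\label{consistency}
\mc J^\tau_t[w,X]=b'\int_0^tw(r,X_r)\,dr+\kappa\,(N_t+\mathrm{err}^\tau_t),
\end{equation}
where $\lim_{\tau\to0}\limsup\PP(\sup_{t\le T}|\mathrm{err}^\tau_t|>\alpha)=0$ for every $\alpha>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The good event.}
A \emph{$\tau$-box} is the product of a $\tau$-window and a subinterval of $[-2/\delta,2/\delta]$ of length $20\ell_\tau$. For a $\tau$-window starting at $s$, let $M_{s,t}$ be the sum of the two martingale terms in \eqref{key}, averaged over $y$ as in $\mc I_{s,t}$. Let $M'_{s,t}$ be obtained from it by inserting in the integrands the indicator of the event
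\[
|X_{r-}-X_s|\le3\ell_\tau,\qquad w(r-,u)\le2w(s,X_s)\ \text{ for }|u-X_s|\le5\ell_\tau .
\]
Let $\mc G_\delta$ be the event on which the following hold for all $\tau_0\le\tau\le\delta$.
\begin{itemize}
\item[(G1)] The oscillation of $h$ on each $\tau$-box is at most $\tau^{0.24}$.
\item[(G2)] For each rectangle $Q$ in a $\tau$-box, $|\mc B(Q)|\le\tau^{1.04}\min w$, where the minimum is over the box.
\item[(G3)] On each $\tau$-window, $|M'_{s,t}|\le\tau^{0.65}w(s,X_s)$.
\item[(G4)] In case (L), the walk makes at most $\tau_0^{-0.01}$ jumps in each $\tau_0$-window. Also, $|E_t-E_s|\le n^{-0.994}w(s,X_s)$ whenever $s\in\tau_0\ZZ$ and $0\le t-s\le n^{-0.99}$.
\end{itemize}

Each $\tau$-box lies in one of $O(\delta^{-1}\tau^{-2})$ fixed boxes of twice the width. Consider one of these. By Lemma \ref{l:height} and chaining, the oscillation of $h$ on it has $L^p$ norm at most $C_p\tau^{0.245}$. In case (L) the chaining stops at cells of size $n^{-2}\times n^{-1}$. The largest oscillation on such a cell is $\prec n^{-1/2}\le C\tau^{1/3}$.

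By Lemma \ref{l:quad}, a rectangle occupying fractions $\alpha_1$ and $\alpha_2$ of the sides of the box satisfies
\[
\|\mc B(Q)/w(\text{corner of the box})\|_p\le C_p\tau^{1.05}(\alpha_1\alpha_2)^{1/2}.
\]
Kolmogorov's criterion in two parameters then bounds the $L^p$ norm of the supremum over $Q$ by $C_p\tau^{1.05}$.

The martingale $M'/w(s,X_s)$ has bracket at most $C(\tau\ell_\tau+\lambda\tau)\le C\tau^{4/3}$ and jumps at most $C/n\le C\tau^{2/3}$. The terms involving $\lambda$ and $n$ are absent in case (M). By \eqref{bdg}, its supremum has $L^p$ norm at most $C_p\tau^{2/3}$.

Taking $p$ large and summing over boxes and scales, we see that (G1)--(G3) fail with probability $O(\delta)$.

The first part of (G4) follows from Poisson tails. For the second, apply Proposition \ref{p:repl} to the times $t$ in a grid of mesh $n^{-2}$. Between grid points, use \eqref{weight} and the fact that the integrand of $E$ is $O(W_r)$. So (G4) fails with probability $o(1)$.

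\medskip
\noindent\textbf{Step 2: The induction.}
Work on $\mc G_\delta$, with $\delta$ small, and stop all processes when $|X|$ first reaches $1/\delta$. In case (L), the oscillation bound holds at scale $\tau_0$ by (G4). In case (M) it holds at all sufficiently small scales, because $X$ is Lipschitz.

Assume that it holds at all scales smaller than $\tau$, and fix a $\tau$-window starting at $s$. The oscillation of $X$ on it is at most $2\ell_\tau$. We claim that, for $t$ in the window and $|y-X_s|\le5\ell_\tau$,
\begin{equation}\label{young}
\Big|\int_s^t\!\!\int_y^{X_r}\bb\,du\,dr\Big|\le C\tau^{1.03}w(s,X_s).
\end{equation}
Let $r(\tau')$ be the left endpoint of the $\tau'$-window containing $r$, with $r(0)=r$. Write
\[
\int_y^{X_r}=\int_y^{X_s}+\sum_{\tau_0<\tau'\le\tau}\int_{X_{r(\tau')}}^{X_{r(\tau'/2)}}+\int_{X_{r(\tau_0)}}^{X_r}.
\]
After integration in $r$, the first term is one rectangle in a $\tau$-box. In the sum, each $\tau'$-window contributes one rectangle in a $\tau'$-box. In the last term, each $\tau_0$-window contributes at most $\tau_0^{-0.01}$ rectangles. By (G1) and (G2), the total divided by $w(s,X_s)$ is at most
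\[
C\sum_{\tau'\le\tau}\tau\,(\tau')^{0.04}+C\tau\,\tau_0^{0.03}.
\]
This proves \eqref{young}.

Now average \eqref{key} over $y$ and divide by $w(s,X_s)$. By (G1), the left side becomes
\[
X_t-X_s+O\big(\tau^{0.24}(\ell_\tau+\tau/\ell_\tau)\big)=X_t-X_s+O(\tau^{0.64}).
\]
On the right side, the first term is $O(\tau)$ and the second is $O(\tau^{1.03})$. We have $M=M'$, so the martingale terms are $O(\tau^{0.65})$. By (G4), the last term is $O(\tau+n^{-0.99})=O(\tau^{0.66})$. Hence $|X_t-X_s|\le C\tau^{0.64}$, which closes the induction if $\delta$ is small.

At scale $\delta$ we obtain $\sup|X|\le T\delta^{-2/5}<1/\delta$. So the stopping never occurs on $\mc G_\delta$. Tightness follows from the oscillation bound and (G1).

\medskip
\noindent\textbf{Step 3: The error term.}
Sum the averaged identity \eqref{key} over the $\tau$-windows. This gives \eqref{consistency}, where $\mathrm{err}^\tau$ has three parts. Let $w^*$ be the supremum of $w$ on $[0,T]\times[-2/\delta,2/\delta]$, which is tight. On $\mc G_\delta$, the quadratic part is at most $C\tau^{0.03}w^*$ by \eqref{young}. The martingale part has bracket at most $C\ell_\tau(w^*)^2$. The part coming from $E$ is at most $Cn^{-0.004}w^*$. Lenglart's inequality concludes the proof.
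\end{proof}

\section{Limit points}

In this section $h$ again denotes the solution of \eqref{she}, and $w=e^{-\gamma h}$.

\subsection{The limiting equation}

Suppose that $h$ is adapted to a filtration for which $d\mc W$ is a white noise. We call a continuous adapted process $X$, with $X_0=0$, a \emph{solution} if the following two conditions hold.
\begin{itemize}
\item[(S1)] Almost surely, for all small $\tau$, the oscillation of $X$ on each $\tau$-window is at most $\tau^{3/5}$.
\item[(S2)] For each $t\le T$, $\mc J^\tau_t[w,X]\to b'\int_0^tw(r,X_r)\,dr$ in probability as $\tau\to0$.
\end{itemize}

\begin{lemma}\label{l:limit}
In case (L), $(h^n,N)$ converges in law to $(h,\sqrt\mu\,\sigma B)$, with $B$ independent of $h$. If the limiting value of $\kappa$ is positive, then in both cases every limit point of the pair (height, position) consists of $h$ and a solution.
\end{lemma}

\begin{proof}
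Let $f$ be smooth with compact support. In case (L), the process
\[
\int\big(h^n(t,u)-h^n(0,u)\big)f(u)\,du-\int_0^t\!\!\int h^n\,\Delta f\,du\,dr
\]
is a martingale for the joint filtration of the environment and the walk. Its jumps vanish. By stationarity, its bracket converges to $2\chi t\|f\|_{L^2}^2$. It has no jump in common with $N$.

If $\mu=0$, then $N\to0$ by \eqref{bracket}. If $\mu>0$, then $\kappa_n\to0$, so the weight tends to $1$ locally uniformly. By \eqref{average} with $\beta=0$, applied to $\sum_zz^2\bar r_z$, we then get $\lrb N_t\to\mu\sigma^2t$. The jumps of $N$ are $O(wn^{-1/2})$. The martingale central limit theorem and Donsker's theorem for $h^n(0,\cdot)$ now give the first claim. The limit is the mild solution because $\EE h(t,u)^2\le C(1+|u|)$.

In both cases the martingale property passes to the limit. So $d\mc W$ is a white noise for the filtration generated by the limiting pair. Conditions (S1) and (S2) follow from Proposition \ref{p:tight}, since $\mu=0$ when $\kappa>0$.
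\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{p:unique}
Let $\kappa>0$. Two solutions $X,X'$ with the same $h$ and the same filtration coincide almost surely.
\end{proposition}

\begin{proof}
If $\gamma=0$, then (S2) says that $X_t=b't$. Assume that $\gamma\ne0$.

\medskip
\noindent\textbf{Step 1: The quadratic term in the limit.}
Let $\mc B^\eps$ be the rectangle function of case (M). By Lemma \ref{l:quad}, these functions are tight as continuous fields. Integrate \eqref{dw} over $[s,t]\times[x+y,x'+y]$, and average over $y\in[0,\ell]$. This expresses the average of $\mc B^\eps$ through $e^{-\gamma h^\eps}$ and a stochastic integral, and both converge in probability. Hence $\mc B^\eps$ converges in probability, locally uniformly, to an additive rectangle function $\mc B$.

The averaged identity passes to the limit, also when $x$ and $x'$ are measurable with respect to the past at time $s$. By Fatou's lemma and the Borel--Cantelli lemma, $h$ and $\mc B$ almost surely satisfy (G1) and (G2) on each compact set, for all small $\tau$.

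\medskip
\noindent\textbf{Step 2: The weighted distance.}
Put $U_t=\int_{X_t}^{X'_t}w(t,u)\,du$. For a $\tau$-window starting at $s$, let $Q_y=[s,t]\times[X_s+y,X'_s+y]$, with signed integrals in space. The averaged identity reads
\[
\mc I_{s,t}[w,X']-\mc I_{s,t}[w,X]=U_t-U_s-\frac1{\ell_\tau}\int_0^{\ell_\tau}\Big(\kappa^2\mc B(Q_y)-\gamma\sqrt{2\chi}\iint_{Q_y}w\,d\mc W\Big)dy .
\]
Sum over the windows up to time $t$, and call $\mc B^\tau_t$ the sum of the averages of $\mc B(Q_y)$.

Below, $K$ denotes finite random constants. Passing from $\tau'$ to $\tau'/2$ changes the contribution of a $\tau'$-window by averages of rectangles lying in $\tau'$-boxes around $X$ and around $X'$. By (S1) and (G2), the change is at most $K(\tau')^{1.04}$. Hence $\mc B^{\tau'}$ converges uniformly to some $\mc B^0$. By (S2), we get $U=M+R$, where
\begin{align*}
M_t&=-\gamma\sqrt{2\chi}\int_0^t\!\!\int_{X_r}^{X'_r}w\,d\mc W,\\
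R_t&=\kappa^2\mc B^0_t+b'\int_0^t\big(w(r,X'_r)-w(r,X_r)\big)\,dr .
\end{align*}
In particular,
\begin{equation}\label{feller}
K^{-1}|U_t|\le\frac{d\lrb M_t}{dt}\le K|U_t|.
\end{equation}

\medskip
\noindent\textbf{Step 3: The remainder.}
Suppose that $|X'_s-X_s|\le3\ell_\tau$ at the start of a small $\tau$-window. Then the rectangles $Q_y$ themselves lie in a $\tau$-box. The telescoping bound of Step 2, together with (G1) and (G2), shows that $R$ oscillates by at most $K\tau^{1.04}$ on this window.

Now let $[s,t]$ be any interval on which $|U|\le\alpha$, with $\alpha$ small. On it, $|X'-X|\le K\alpha$. Choose the least $\tau$ with $\ell_\tau\ge K\alpha$, so that $\tau$ is of order $\alpha^{5/3}$. By (S1), the previous paragraph applies to each window meeting $[s,t]$. There are at most $(t-s)/\tau+2$ of them, so
\begin{equation}\label{rem}
|R_t-R_s|\le K\alpha^{1/15}(t-s+\alpha)\qquad\text{whenever }\sup_{[s,t]}|U|\le\alpha .
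\end{equation}
After enlarging $K$, this holds for all $\alpha\in(0,1]$.

The process $R=U-M$ is adapted. We may therefore stop when \eqref{feller} or \eqref{rem} first fails for a given deterministic $K$. Lemma \ref{l:yw} shows that $U=0$ up to that time. Letting $K\to\infty$, we conclude that $X=X'$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:ode} and \ref{t:main}}

\emph{The case $\kappa>0$.} We argue as in \cite{GK}. Take two sequences of mollified solutions, possibly with different $\varphi$. Together with $h$ they are tight. As in Lemma \ref{l:limit}, each limit point consists of two solutions for a common filtration. These coincide by Proposition \ref{p:unique}. So $bt+\kappa Z^\eps_t$ converges in probability to a solution $X(h)$, which is adapted to $h$ and does not depend on $\varphi$.

By uniqueness, every solution on any filtered space equals $X(h)$. Lemma \ref{l:limit} then gives $(h^n,x^n/n)\to(h,X(h))$ in law. Since $Z^n_t=(x^n_t/n-b_nt)/\kappa_n$, both theorems follow.

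\medskip
\emph{The case $\kappa=0$.} Write $\bar X_t=bt$, and put
\[
\mc K^\tau_t[f]=\mc J^\tau_t[f,\bar X]-b\int_0^tf(r,br)\,dr.
\]
Apply It\^o's formula to $\int_y^{bt}h^\eps(t,u)\,du$ on each window. It shows that $a\mc K^\tau[h^\eps]-Z^\eps$ is a martingale with bracket at most $C\ell_\tau$, uniformly in $\eps$. For fixed $\tau$, we have $\mc K^\tau[h^\eps]\to\mc K^\tau[h]$. So $Z^\eps$ converges in probability to
\[
Z=\lim_{\tau\to0}a\,\mc K^\tau[h].
\]
This process is linear in $h$, hence Gaussian. Its covariance follows from that of $\partial_uh$, which is $\chi(4\pi|t|)^{-1/2}e^{-u^2/4|t|}$ at separation $(t,u)$. This proves Theorem \ref{t:ode}.

On the lattice, put $X^n=x^n/n$, and write the weight as $w^n=1-\kappa_n\phi^n$. Then $\phi^n\to ah$, jointly with $h^n\to h$. Since $\mc J^\tau_t[1,X^n]=b_nt+\kappa_nZ^n_t$, equation \eqref{consistency} becomes
\begin{align*}
Z^n_t={}&\mc J^\tau_t[\phi^n,X^n]-b_n\int_0^t\phi^n(r,X^n_r)\,dr\\
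&+\kappa_nv_2(\rho_n)\int_0^tw^n(r,X^n_r)\,dr+N_t+\mathrm{err}^\tau_t .
\end{align*}
In particular $\sup_t|Z^n_t|$ is tight, so $X^n\to\bar X$. Let $n\to\infty$ and then $\tau\to0$. By Lemma \ref{l:limit}, the right side converges to $Z+\sqrt\mu\,\sigma B$, jointly with $h^n$. \qed

\section{Short and long times}

In this section we prove Theorem \ref{t:times}.

\subsection{Short times}

Let $\tau>0$ be small, not necessarily a power of $2$. Choose a power $\tau'$ of $2$ of order $\tau^{0.9}$. Put $\ell=\ell_{\tau'}$, which is of order $\tau^{0.54}$, and let $s'=(s-\tau')\vee0$ and $x=X_{s'}$.

We first work in case (M), on $\mc G_\delta$. The interval $[s',s+\tau]$ meets at most three $\tau'$-windows. For $t\in[s,s+\tau]$, average \eqref{key} over $y\in[x,x+\ell]$ and divide by $w(s,x)$. By (G1), the left side equals
\[
X_t-X_s-\frac\gamma\ell\int_s^t\big(h(r,x+\ell)-h(r,x)\big)\,dr+O\big(\ell(\tau')^{0.24}+\tau\ell^{-1}(\tau')^{0.48}\big).
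\]
The error is $O(\tau^{0.756})$. By \eqref{young}, the right side is $O(\tau^{0.92})$ plus a martingale with bracket $O(\tau^{1.54})$. These bounds are uniform in $\eps$. So, for the limit process,
\begin{equation}\label{short}
X_t-X_s=\frac\gamma\ell\int_s^t\big(h(r,x+\ell)-h(r,x)\big)\,dr+o(\tau^{3/4})
\end{equation}
in probability, uniformly in $t\in[s,s+\tau]$.

If $s=0$, then $x=0$. If $s>0$, split $h(r,\cdot)$ into the heat evolution of $h(s',\cdot)$ and the stochastic convolution over $[s',r]$. The function $h(s',\cdot)$ is Brownian, hence locally $0.48$-H\"older. So the first part contributes $O(\tau(\tau')^{-0.26})=o(\tau^{3/4})$ to \eqref{short}, locally uniformly in $x$. The second part is independent of $x$ and stationary in space. Therefore replacing $x$ by $0$ does not change the limit in law.

By scaling, we are left with the Gaussian process
\[
\frac\gamma{\ell'}\int_0^t\big(h(r,\ell')-h(r,0)\big)\,dr,\qquad\ell'=\ell/\sqrt\tau\to0.
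\]
Its covariance converges to that of the stated fractional Brownian motion. Its increments over a time $t$ have variance at most $Ct^{3/2}$, which gives tightness. This proves i).

\subsection{Long times}

A fractional Brownian motion that has risen steeply tends to keep rising. We show that $X$ cannot do so, because the environment ahead of it is fresh.

Suppose that $X_t-mt$ has the law of $\varsigma F_t$, where $F$ is a standard fractional Brownian motion of index $3/4$. By i), $\varsigma\neq0$, and we may take $\varsigma>0$. We assume that $m\ge0$, the other case being its mirror image.

Let $X^{t,x}$ be the limit of the mollified solutions started from $x$ at time $t$. By stationarity, $X^{t,x}_{t+\cdot}-x$ has the law of $X$. Solutions of an ordinary differential equation do not cross. So, on the event $\{X_t<x\}$, we have $X\le X^{t,x}$ after time $t$.

For $t>0$, put $\tilde X_r=(X_{tr}-mtr)/(\varsigma t^{3/4})$, which has the law of $F$. For $R>20$, put $x=mt+1.2R\varsigma t^{3/4}$, and define
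\begin{align*}
G_1&=\big\{\tilde X_1\in[R,R+1],\ \max\nolimits_{[0,1]}\tilde X<1.1R\big\},\\
G_2&=\big\{|X^{t,x}_{t+r}-x-mr|<\varsigma t^{3/4}\text{ for all }r\le t\big\}.
\end{align*}
The probability $p$ of $G_2$ is positive and depends on neither $t$ nor $R$. On $G_1\cap G_2$ we have $\tilde X_2\le1.2R+1$.

The process $F_r-F_1\EE[F_rF_1]$ is independent of $F_1$. Moreover $\EE[F_rF_1]\le1$ for $r\le1$, while $\EE[F_2F_1]=\sqrt2$. So we can fix $R$ such that $\PP(G_1)>0$ and
\begin{equation}\label{contra}
\PP(G_1\cap G_2)\le\tfrac12\,p\,\PP(G_1)\qquad\text{for all }t .
\end{equation}
Note that $\PP(G_1)$ does not depend on $t$.

A mollified solution, stopped when it reaches a given level, depends only on the field up to distance $O(\eps)$ beyond that level. Hence, after a translation in space, $G_1$ depends only on $\partial_uh$ in $[0,2t]\times(-\infty,-L]$, and $G_2$ only on $\partial_uh$ in $[0,2t]\times[L,\infty)$. Here $L$ is of order $t^{3/4}$. We show that these two restrictions are asymptotically independent.

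Normalize $h(0,0)=0$, and write $h=h^-+h^+$, where $h^\pm$ is driven by the initial datum and the noise on $\{\pm u>0\}$. These two fields are independent. Let $\mathsf e$ be a smooth cutoff with bounded derivatives, equal to $1$ on $(-\infty,-L]$ and to $0$ on $[-L+1,\infty)$. The field
\[
\tilde h(r,u)=h(r,u)-\mathsf e(u)h^+(r,u)-\mathsf e(-u)h^-(r,u)
\]
equals $h^-$ for $u\le-L$ and $h^+$ for $u\ge L$. It has the same initial datum as $h$. It solves \eqref{she} with an additional adapted drift, namely $2\mathsf e'\partial_uh^++\mathsf e''h^+$ and its mirror image.

By Gaussian heat kernel bounds, the expected squared $L^2([0,2t]\times\RR)$ norm of this drift is at most $Ce^{-\sqrt t/C}$. Girsanov's theorem and Pinsker's inequality show that the total variation distance between the laws of $\tilde h$ and $h$ tends to zero. Therefore $\PP(G_1\cap G_2)\to p\,\PP(G_1)$ as $t\to\infty$. This contradicts \eqref{contra} and proves ii). \qed

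\appendix

\section{A uniqueness lemma}

The following variant of the Yamada--Watanabe argument allows a remainder of unbounded variation.

\begin{lemma}\label{l:yw}
Let $U=M+R$ be a continuous adapted process with $U_0=0$, where $M$ is a continuous local martingale. Let $\zeta\le T$ be a stopping time, and let $K\ge1$ and $\vartheta\in(0,1)$ be constants. Assume that, on $[0,\zeta]$,
\begin{itemize}
\item[i)] $K^{-1}|U_t|\le d\lrb M_t/dt\le K|U_t|$;
\item[ii)] $|R_t-R_s|\le K\alpha^\vartheta(t-s+\alpha)$ whenever $\sup_{[s,t]}|U|\le\alpha\le1$.
\end{itemize}
Then $U=0$ on $[0,\zeta]$.
\end{lemma}

\begin{proof}
On an enlarged space, continue $U$ after $\zeta$ as a solution of $dU=|U|^{1/2}dB$, keeping $R$ constant. Then i) and ii) hold at all times. Put $f(x)=x-x^{1+\vartheta/2}$. Let $x_0$ be small enough for the estimates below, and such that $1/2\le f'\le1$ on $[0,2x_0]$.

Let $S$ be a stopping time with $|U_S|=x\in(0,x_0]$. A \emph{step} from $S$ ends at the time $S'$ at which $|U|$ leaves $(x/2,2x)$, or at $S+x$ if that is earlier. We write $\delta$ for increments over the step, and $\EE_S$ for the conditional expectation at time $S$.

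By ii), $|\delta R|\le Cx^{1+\vartheta}$. Thus $M-M_S$ is bounded during the step, and $|\EE_S\,\delta U|\le Cx^{1+\vartheta}$. Either $S'=S+x$, in which case $\delta\lrb M\ge x^2/(2K)$, or $|\delta M|\ge x/4$. Since $\EE_S(\delta M)^2=\EE_S\,\delta\lrb M$, we deduce from i) that
\[
\EE_S(\delta U)^2\ge x^2/C,\qquad \EE_S(S'-S)\ge x/C .
\]
Taylor's formula gives
\begin{equation}\label{super}
\EE_Sf(|U_{S'}|)-f(x)\le Cx^{1+\vartheta}-C^{-1}x^{1+\vartheta/2}\le0 .
\end{equation}

Fix $\eps<x_0/2$, and put $\Phi(x)=\max\{f(|x|)-f(\eps),0\}$. Define stopping times $S_0=0,S_1,\dots$ as follows. If $|U_{S_k}|<\eps/2$, wait until $|U|=\eps/2$, or until time $T$ if that is earlier. Otherwise, make a step. Stop at the first $k=k^*$ for which $S_k\ge T$ or $|U_{S_k}|>x_0$. By the continuity of $U$, the index $k^*$ is finite.

Waiting does not change $\Phi(U)$. By \eqref{super}, a step from $x\ge2\eps$ does not increase it in conditional mean. A step from $x\in[\eps/2,2\eps)$ increases it by at most $4\eps\le C\,\EE_S(S'-S)$, and during such a step $\eps/4\le|U|\le4\eps$. Therefore
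\[
\EE\,\Phi(U_{S_{k^*}})\le C\,\EE\int_0^{T+1}\mathbf 1\{\eps/4\le|U_t|\le4\eps\}\,dt .
\]
The right side tends to zero as $\eps\to0$, by dominated convergence. If $\sup_{[0,T]}|U|>2x_0$, then $\Phi(U_{S_{k^*}})\ge f(x_0)-f(\eps)$. So this event has probability zero. Since $x_0$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\end{document}
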